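\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.9cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}
\newtheorem{defn}[theo]{Definition}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}{Lemma}
\newenvironment{pf}[1][Proof]{\par\noindent{\sc #1:} }{\hfill$\Box$\par\medskip}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathcal T}
\newcommand{\V}{\mathcal V}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\G}{\mathcal G}
\newcommand{\De}{\mathcal D}
\newcommand{\HH}{\mathcal H}
\newcommand{\Der}{\mathrm D}
\newcommand{\ot}{\otimes}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\id}{id}

\title{Cohomology of Chern-Simons Observables}
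\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Alekseev and Schomerus \cite{AS} asked for a cohomology theory of the
quantized moduli space of flat connections on a surface. We construct
and compute one for every simple Lie algebra, every genus and every
positive integer level. The spaces of conformal blocks form a module
over the untruncated Chern-Simons observables. We prove that the Yoneda
algebra of this module, taken in the derived skein category, is
isomorphic to the Atiyah-Bott cohomology ring of the moduli stack of
bundles. In particular it is graded commutative and does not depend on
the level. In genus at least three the isomorphism can be chosen to
commute with the mapping class group. The generator of degree two is
the obstruction to varying the level.
\end{abstract}

\tableofcontents

\section{Introduction}

The moduli algebra of \cite{AGS} is a quantization of the functions on
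the moduli space of flat connections on a surface. At an integer level
its definition involves a truncation, which discards the
representations of the quantum group that have quantum dimension zero.
Alekseev and Schomerus \cite{AS} proved that the truncated algebra is
the full matrix algebra on a space of conformal blocks. Their paper
ends with a question. The classical moduli space has many interesting
cohomology classes \cite{AB,Wi,JK}. What corresponds to them after
quantization?

A matrix algebra has no higher Hochschild cohomology, and we shall see
that the truncated theory is acyclic in a much stronger sense. The
classes are found in the part of the theory that truncation removes.
We keep the conformal blocks, regard them as a module over the
\emph{untruncated} observables, and compute the self-extensions of this
module. The answer is the cohomology ring that Atiyah and Bott found
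for the classifying space of the gauge group. No classical limit is
taken: the whole ring is present already at level one.

Part I recalls the classical ring and the quantum observables, and
defines the cochain complex. The results are stated in Section 4.
Part II contains the proofs. Sections 5 and 6 treat discs, Section 7
the truncated theory, and Section 8 closed surfaces. The action of the
mapping class group is determined in Section 9. Section 10 describes
what remains open; in particular, we obtain the ring of the moduli
stack but not the intersection pairing of the compact moduli space.

We use combinatorial quantization in the form given to it in
\cite{BBJ,Co,KT}, together with factorization homology \cite{HA,AF}.
The representation theory of Section 5 rests on
\cite{AP,AST,Gr}. The passage from discs to surfaces is modelled on
the local-to-global approach to the Atiyah-Bott formula in \cite{GL}.

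\part{Background Review}

\section{Flat Connections and the Atiyah-Bott Ring}

Let $K$ be a compact, simple, simply connected Lie group. Denote its
complexified Lie algebra by $\mathfrak g$ and its exponents by
$1=e_1<e_2\le\dots\le e_r$. Let $\Sigma$ be a closed connected oriented
surface of genus $g$. All cohomology has complex coefficients, and
$\Sym$ denotes the free graded commutative algebra.

The classifying space of the gauge group $\G=\mathrm{Map}(\Sigma,K)$ is
$B\G=\mathrm{Map}(\Sigma,BK)$. It has the homotopy type of the moduli
stack of holomorphic $K_\C$-bundles, for any complex structure on
$\Sigma$. The universal bundle on $\Sigma\times B\G$ has characteristic
classes of degrees $2e_i+2$, and their K\"unneth components generate
the cohomology of $B\G$ freely \cite{AB}. Thus, if $Q$ is a graded
vector space with basis in degrees $2e_1,\dots,2e_r$, then
\begin{equation}\label{AB}
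H^*(B\G)\cong\Sym\bigl(H^*(\Sigma)\ot Q\bigr).
\end{equation}
The mapping class group acts on the right hand side through
$H^*(\Sigma)$. For the based loop group one has
$H^*(\Omega K)\cong\Sym Q$, with $Q$ primitive.

For $g\ge2$ the ring (\ref{AB}) maps onto the equivariant cohomology
$H^*_K(\Hom(\pi_1\Sigma,K))$ of the space of flat connections, and the
map is bijective in degrees below $2g$ \cite{AB,Ra}. The intersection
formulas of \cite{Wi,JK} are formulas for products of these
generators.

\section{Quantum Observables and their Cochains}

\subsection{Tilting modules and truncation}

Fix an integer level $k\ge1$ and put $\kappa=k+h^\vee$. Normalize the
scalar product by $(\theta,\theta)=2$ for the highest root $\theta$.
Put $q=\exp(\pi i/m\kappa)$, where $m\in\{1,2,3\}$ is the ratio of the
squared lengths of long and short roots. We work with
finite-dimensional modules of type one over Lusztig's quantum group
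$U_q(\mathfrak g)$. For a dominant weight $\lambda$ we write
$\Delta(\lambda)$, $\nabla(\lambda)$ and $T(\lambda)$ for the Weyl
module, the dual Weyl module and the indecomposable tilting module.
Tilting modules form a ribbon category $\T$.

Let $P_k$ be the set of dominant weights $a$ with $(a,\theta)\le k$.
The affine Weyl group $W\ltimes\kappa Q^\vee$ acts by
$w\cdot\lambda=w(\lambda+\rho)-\rho$. Let $W^+$ be the set of its
elements that carry $P_k$ to dominant weights. A dominant weight is
either \emph{singular}, that is, has a nontrivial stabilizer, or equals
$w\cdot a$ for unique $w\in W^+$ and $a\in P_k$. Bott's formula
\cite{Bo} for the length function reads
\begin{equation}\label{Bott}
\sum_{w\in W^+}t^{\ell(w)}=\prod_{i=1}^r(1-t^{e_i})^{-1}.
\end{equation}
We need the following standard facts \cite{AP,An,Sa,BK}.
\begin{itemize}
\item[(T1)] $\Ext^i(\Delta(\lambda),\nabla(\mu))$ is $\C$ for $i=0$,
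$\lambda=\mu$, and is zero otherwise. The module $T(\lambda)$ contains
$\Delta(\lambda)$, with quotient filtered by modules $\Delta(\mu)$,
$\mu<\lambda$. Hence $\Delta(\lambda)$ has a finite coresolution by
tilting modules, and the homotopy category $K^b(\T)$ is equivalent to
the bounded derived category of modules.
\item[(T2)] (Linkage.) Weights in different orbits of the affine Weyl
group belong to different blocks.
\item[(T3)] (Translation; cf.\ \cite[II.7]{Ja}.) Let $a\in P_k$ and
$1\ne w\in W^+$. There are a simple reflection $s$ with $ws\in W^+$ and
$\ell(ws)=\ell(w)-1$, and an exact sequence
\[
0\to\Delta(w\cdot a)\to\Theta\to\Delta(ws\cdot a)\to0,
\]
in which $\Theta$ is a direct summand of $T\ot\Delta(\mu)$ with $T$
tilting and $\mu$ singular.
\item[(T4)] $T(\lambda)$ has nonzero quantum dimension exactly for
$\lambda\in P_k$. The quotient $\V$ of $\T$ by the negligible morphisms
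is a modular fusion category with simple objects labelled by $P_k$.
\end{itemize}
In (T3) one translates through an integral weight in the interior of a
wall of the fundamental alcove. Such weights exist on all walls because
$k\ge1$. The ribbon functor $F:\T\to\V$ is the truncation.

\subsection{Skein categories and conformal blocks}

For an oriented surface $X$ let $\T_X$ be the skein category of $\T$
\cite{Co}. An object is a finite set of points of $X$, each with a
framing vector, a sign and a tilting module. Morphisms are linear
combinations of coloured ribbon graphs in $X\times[0,1]$, modulo the
relations that hold in balls. Define $\V_X$ in the same way, with the
same objects and with the relations of $\V$.

These categories are functorial for orientation preserving embeddings,
and isotopic embeddings give isomorphic functors. A disjoint union
gives a tensor product of linear categories. For a disc we recover $\T$
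and $\V$ up to equivalence. Skein categories collect the moduli
algebras for all choices of marked points, and the intertwiners between
them, in one object; see \cite{BBJ,Co} for the comparison with graph
algebras.

A \emph{module} over a linear category is a linear functor to vector
spaces. Since $\V$ is modular, $\V_\Sigma$ is Morita equivalent to $\C$
\cite{KT}. Its unique simple module $V$ is the module of conformal
blocks. This is the categorical form of the main theorem of \cite{AS}:
if $x$ consists of points coloured by $I_1,\dots,I_n\in P_k$, then
$V(x)$ is the space called $W^0_g(I_1,\dots,I_n)$ there. Through $F$ we
regard $V$ as a module over $\T_\Sigma$, and hence over $\T_U$ for
every open $U\subset\Sigma$.

\subsection{Local cochains}

Let $M$ be a module with finite-dimensional values over a small linear
category $\B$. The Hochschild cochains
\[
C^n(\B,M)=\prod_{x_0,\dots,x_n}
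\Hom\bigl(\B(x_{n-1},x_n)\ot\dots\ot\B(x_0,x_1),\,
\Hom(M(x_0),M(x_n))\bigr)
\]
form a differential graded algebra. Its cohomology is the Yoneda
algebra $\Ext_\B(M,M)$, which is the graded dual of $\Tor^\B(M^*,M)$.

Contravariant functors also act on cochains. Suppose that
$j:\B\to\B'$ is a contravariant equivalence and $M\cong(M'\circ j)^*$.
Reverse the order of the arguments, transpose the values, and multiply
by $(-1)^{n(n+1)/2}$. This gives a graded anti-homomorphism
\begin{equation}\label{rev}
C^*(\B',M')\to C^*(\B,M).
\end{equation}
On cohomology it is dual to the map which exchanges the two arguments
of $\Tor$. For simple modules this map on cohomology depends only on
the isomorphism class of $j$.

Let $\De(X)$ be the poset of open subsets of $X$ that are finite
disjoint unions of open discs. The empty set is included.

\begin{defn}{\em (Cohomology of the observables)}
The algebra $\HH^*(\Sigma)$ is the cohomology of the double complex
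\begin{equation}\label{double}
C^{p,n}=\prod_{U_0\subset\dots\subset U_p}C^n(\T_{U_0},V),
\qquad U_i\in\De(\Sigma),
\end{equation}
with the \v Cech and Hochschild differentials and the cup product.
\end{defn}

This is the Yoneda algebra of $V$ in the derived skein category. To see
this, write $\Der(\B)$ for the derived $\infty$-category of
$\B$-modules. Derived combinatorial quantization assigns to $\Sigma$ the
factorization homology
\[
\int_\Sigma\Der(\T)=\mathop{\rm colim}_{U\in\De(\Sigma)}\Der(\T_U),
\]
a colimit of presentable $\C$-linear categories. Such a colimit is the
limit along the right adjoints, which here are the restriction
functors. So the restrictions of $V$ define an object of this category.
Its derived endomorphism algebra is the homotopy limit of the algebras
$C^*(\T_U,V)$, and this is (\ref{double}).

\section{Summary of Results}

\subsection{The cohomology ring}

\begin{theo}{\em (Quantum Atiyah-Bott theorem)}\label{main}
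Let $\mathfrak g$ be any simple Lie algebra, $k\ge1$ and $g\ge0$. There
is an isomorphism of graded algebras
\[
\HH^*(\Sigma)\cong H^*(B\G).
\]
In particular $\HH^*(\Sigma)$ is a free graded commutative algebra with
Poincar\'e series
\[
\prod_{i=1}^r\frac{(1+t^{2e_i+1})^{2g}}{(1-t^{2e_i})(1-t^{2e_i+2})}\ .
\]
\end{theo}

Yoneda algebras are in general noncommutative, and $\T_\Sigma$ has no
evident tensor product that would explain the commutativity. It will
come from the orientation reversing diffeomorphisms of $\Sigma$.

The theorem gives $\HH^1(\Sigma)=0$ and $\dim\HH^2(\Sigma)=1$. The
classical generator of degree two is the class of the symplectic form,
whose integrality quantizes the level. The quantum generator plays the
same role.

\begin{prop}{\em (The class of degree two)}\label{level}
The line $\HH^2(\Sigma)$ is spanned by the obstruction to extending $V$
along the first order deformation of $q$.
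\end{prop}

\subsection{The action of the mapping class group}

The mapping class group acts projectively on conformal blocks. The
scalar ambiguity disappears on cochains.

\begin{theo}{\em (Equivariance)}\label{equiv}
The mapping class group of $\Sigma$ acts on $\HH^*(\Sigma)$ by algebra
automorphisms. It preserves a multiplicative filtration whose
associated graded algebra is equivariantly isomorphic to $H^*(B\G)$.
For $g\ge3$ the Torelli group acts trivially, and the isomorphism of
Theorem \ref{main} can be chosen to be equivariant.
\end{theo}

\subsection{Comparison to other approaches}

Two existing pictures make Theorem \ref{main} plausible. In brane
quantization \cite{GW} the conformal blocks correspond to the compact
moduli space, viewed as a Lagrangian in its complexification, and the
self-extensions of a Lagrangian brane should be its cohomology. In the
Betti Langlands program \cite{BN} skein categories are compared with
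twisted sheaves on moduli stacks of bundles, where a local system of
rank one has (\ref{AB}) as its Yoneda algebra. Theorem \ref{main} can be
read as a test of both pictures at integer level. Its proof uses
neither.

For a disc we shall find $H^*(\Omega K)$. This is the quantum group
analogue of classical results on the Lie algebra cohomology of
integrable modules over affine Lie algebras \cite{GaLe,Ku}. We give a
direct proof, because we need its compatibility with gluing and with
reversal of orientation.

Derived skein theory is developed in \cite{MW,Bai}. Cohomology with an
action of the mapping class group also appears in the derived block
spaces of non-semisimple modular categories \cite{LMSS}. Those are
$\Ext$ groups in a finite tensor category, and they replace the space
of conformal blocks. Here that space is unchanged and the extensions
are taken over the observables. We are not aware of an earlier
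computation of $\HH^*(\Sigma)$.

\part{Computation of the Cohomology}

The computation goes from small surfaces to large ones. One disc
contributes a polynomial algebra (Section 5). Several discs contribute
a tensor power of this algebra, multiplied by a factor from the
truncated theory (Section 6). That factor has no cohomology over
$\De(\Sigma)$ (Section 7). A spectral sequence then assembles the local
answers. A hyperelliptic involution forces it to degenerate, and a
reflection of $\Sigma$ determines the product (Section 8).

\section{The Yoneda Algebra of a Disc}

For $a\in P_k$ let $S_a=\Hom_\V(a,F(-))$. This is a simple $\T$-module.
We put
\[
Y_a=\Ext_\T(S_a,S_a),\qquad Y=Y_0.
\]
In this section we find the size of $Y_a$ and prove that it is
commutative.

\subsection{Weyl modules and duality}

By (T1), $F$ extends to a triangulated functor from the bounded derived
category of modules to $K^b(\V)$. The following lemma is known; compare
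\cite[Proposition 2.4]{Gr}.

\begin{lemma}\label{weyl}
We have $F\Delta(\mu)=0$ for singular $\mu$, and
$F\Delta(w\cdot a)\cong a[-\ell(w)]$ for $w\in W^+$, $a\in P_k$.
\end{lemma}

\begin{pf}
If $\mu$ is singular, then by (T2) the module $\Delta(\mu)$ has a
coresolution by sums of modules $T(\nu)$ with $\nu$ singular. These are
killed by $F$. Since $F$ is monoidal, it also kills $T\ot\Delta(\mu)$
for tilting $T$, and hence the module $\Theta$ of (T3). Therefore
$F\Delta(w\cdot a)\cong F\Delta(ws\cdot a)[-1]$. The claim follows by
induction from $\Delta(a)=T(a)$.
\end{pf}

The diagram automorphism $-w_0$ defines a ribbon automorphism $\omega$
of $\T$. Put $d(M)=\omega(M)^*$. This is a contravariant equivalence
with $d(T(\lambda))\cong T(\lambda)$.

Modules over $\T$ are the same as modules over the algebra with local
units
\[
B=\bigoplus_{\lambda,\mu}\Hom(T(\lambda),T(\mu)).
\]

\begin{lemma}\label{dual}
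Up to an isomorphism of functors, $d$ is given by an anti-involution
$b\mapsto b^t$ of $B$ which fixes the identity of each $T(\lambda)$.
\end{lemma}

\begin{pf}
The module $d(M)$ is the linear dual of $M$, on which the quantum group
acts through the composite of $\omega$ and the antipode. Compose this
anti-automorphism with Lusztig's symmetry $T_{w_0}$ \cite{Lu}. The
result fixes the Cartan part and exchanges $E_i$ with $F_i$, up to
scalars and powers of $K_i$. Conjugation with a Gaussian function of
the weight removes these factors. Both $T_{w_0}$ and the Gaussian act
on modules by natural invertible operators. So $d$ is isomorphic to the
contravariant duality given by the anti-involution
$E_i\leftrightarrow F_i$.

Take a nondegenerate contravariant form on $T(\lambda)$ and symmetrize
it. It remains nonzero on the highest weight line. As
$\End T(\lambda)$ is local, it remains nondegenerate. Let $b^t$ be the
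adjoint of $b$ for these symmetric forms.
\end{pf}

\subsection{Extensions of the simple modules}

\begin{prop}{\em (Cohomology of one disc)}\label{disc}
Let $a,b\in P_k$.
\begin{enumerate}
\item If $a\ne b$, then $\Ext_\T(S_a,S_b)=0$.
\item The Poincar\'e series of $Y_a$ is $\prod_i(1-t^{2e_i})^{-1}$.
\item The anti-automorphism of $Y_a$ induced by $d$ through (\ref{rev})
is multiplication by $(-1)^j$ in degree $2j$. In particular, $Y_a$ is
commutative.
\end{enumerate}
\end{prop}

\begin{pf}
List the dominant weights as $\lambda_1,\lambda_2,\dots$, compatibly
with the dominance order. Let $J_i\subset B$ be the ideal generated by
the identities of $T(\lambda_1),\dots,T(\lambda_i)$. Put
$M_\lambda=\Hom(\Delta(\lambda),-)$. For a left $B$-module $M$, let
$M^t$ be the right module obtained from the anti-involution. The basis
theorem \cite[Theorem 3.1]{AST}, which is a consequence of the highest
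weight structure (T1), gives isomorphisms of bimodules
\begin{equation}\label{cell}
J_i/J_{i-1}\cong M_\lambda\ot M_\lambda^t,\qquad
uv^t\mapsto u|_{\Delta(\lambda)}\ot v|_{\Delta(\lambda)}.
\end{equation}
Here $\lambda=\lambda_i$, and $u,v$ are maps from $T(\lambda)$ to
tilting modules. The anti-involution preserves $J_i$ and acts on
(\ref{cell}) by exchanging the two factors.

Choose projective resolutions $P_a\to S_a$. Since $S_b^t\cong S_b^*$,
the complex
\begin{equation}\label{PBP}
P_b^t\ot_BB\ot_BP_a
\end{equation}
computes $\Tor^\T(S_b^*,S_a)$. The ideals $J_i$ give an exhaustive
increasing filtration of it. The layers are
$C_{b,\lambda}\ot C_{a,\lambda}$, where
$C_{a,\lambda}=P_a^t\ot_BM_\lambda$.

If $T^\bullet$ is a tilting coresolution of $\Delta(\lambda)$, then
$\Hom(T^\bullet,-)$ is a projective resolution of $M_\lambda$, by (T1).
Thus $C_{a,\lambda}$ is quasi-isomorphic to the dual of
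$\Hom_\V(a,FT^\bullet)$. By Lemma \ref{weyl} it is acyclic unless
$\lambda=w\cdot a$. In that case its homology is a line in degree
$\ell(w)$.

For $a\ne b$ all layers are therefore acyclic, which proves the first
claim. For $a=b$ each $w\in W^+$ contributes a line in degree
$2\ell(w)$. All these degrees are even, so nothing cancels. The second
claim now follows from (\ref{Bott}).

For $a=b$ the duality acts on (\ref{PBP}) by the involution
$x\ot c\ot y\mapsto(-1)^{|x||y|}y\ot c^t\ot x$. On each layer this is
the graded flip. On the tensor square of a line in degree $j$ the
graded flip is $(-1)^j$. An involution which is a scalar on the
associated graded space is itself that scalar. Finally, multiplication
by $(-1)^j$ in degree $2j$ is an automorphism of $Y_a$. Since it is
also an anti-automorphism, $Y_a$ is commutative.
\end{pf}

The last step is Gelfand's trick. We shall use it again for closed
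surfaces.

\section{Unions of Discs}

In this section $U$ is a finite disjoint union of oriented discs, and
all embeddings preserve orientation. We show that the algebras $Y_a$
are canonically isomorphic to $Y$ and describe their behaviour when
several discs are embedded in one.

\subsection{Inserting homology classes}

It is easier to begin with homology. For objects $x,y$ over $U$ put
\[
\Gamma_U(x,y)=\Tor^{\T_U}\bigl(\V_U(-,y),\V_U(x,-)\bigr).
\]
This is a graded bimodule over $\V_U$ whose part of degree zero is
$\V_U$. It is covariant for embeddings, and it takes disjoint unions to
tensor products. Put
\[
H=\Gamma_{\R^2}(\emptyset,\emptyset)=\Tor^\T(S_0^*,S_0),
\]
so that $Y$ is the graded dual of $H$.

Any two embeddings of $n$ numbered discs in a disc $D$ are isotopic.
They give isomorphic functors, and therefore the same map on
$\Gamma(\emptyset,\emptyset)$. For $n=1$ this identifies
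$\Gamma_D(\emptyset,\emptyset)$ with $H$. For general $n$ it makes $H$
a commutative associative algebra. An embedding $U\to U'$ then induces
a map $H^{\ot\pi_0U}\to H^{\ot\pi_0U'}$, which multiplies the factors
that land in the same component.

\begin{lemma}\label{insert}
There are isomorphisms of $\V_U$-bimodules
\[
\Phi_U:H^{\ot\pi_0U}\ot\V_U\to\Gamma_U,
\]
natural for embeddings and compatible with disjoint unions.
\end{lemma}

\begin{pf}
First let $U=D$ be a disc. Given an object $x$ and $h\in H$, choose
disjoint discs $D_0,D_1\subset D$ with $x\subset D_1$. Let
$h_x\in\Gamma_D(x,x)$ be the image of
\[
h\ot\id_x\in\Gamma_{D_0}(\emptyset,\emptyset)\ot\Gamma_{D_1}(x,x).
\]
This image is unchanged when $D_0$ is made smaller, or when $D_1$ is
replaced by small discs around the points of $x$. As $D\setminus x$ is
connected, $h_x$ is independent of all choices.

A morphism $f:x\to y$ is represented by graphs over a relatively
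compact disc $D_1\subset D$. Taking $D_0$ disjoint from $D_1$, we see
that $fh_x=h_yf$, since both are the image of $h\ot f$. Hence
$\Phi_D(h\ot f)=fh_x$ is a map of bimodules.

To prove that it is bijective we may take $x$ and $y$ to be single
points coloured by $a,b\in P_k$. For $a\ne b$ both sides vanish by
Proposition \ref{disc}. For $a=b$ they have the same finite dimension
in each degree, so it suffices to show that $h\mapsto h_x$ is
injective. Embed $D$ in a larger disc, together with a second disc
containing the dual object $x^*$. Tensoring with $\id_{x^*}$ sends
$h_x$ to $h_{x\sqcup x^*}$. Composing with a cup and a cap then gives
$\dim_q(a)\,h$. This proves injectivity, because $\dim_q(a)\ne0$.

For general $U$ let $\Phi_U$ be the tensor product of these maps. It
remains to check naturality for an embedding of $U$ in a single disc
$D'$. The image in $\Gamma_{D'}(x,x)$ of
$\Phi_U(h_1\ot\dots\ot h_n\ot\id_x)$ is obtained by placing the classes
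$h_i$ in arbitrarily small disjoint discs in $D'\setminus x$. These can
be enclosed in one disc in $D'\setminus x$. So the image is
$(h_1\cdots h_n)_x$, as required.
\end{pf}

\subsection{The presheaf of Yoneda algebras}

Let $\delta:Y\to Y\ot Y$ be dual to the product of $H$. Together with
the augmentation it makes $U\mapsto Y^{\ot\pi_0U}$ a contravariant
functor.

\begin{prop}{\em (Cohomology of several discs)}\label{discs}
With the coproduct $\delta$, the algebra $Y$ is a Hopf algebra
isomorphic to $\Sym Q\cong H^*(\Omega K)$. For every $\V_U$-module $M$
with finite-dimensional values there are isomorphisms of algebras
\begin{equation}\label{presheaf}
\Ext_{\T_U}(M,M)\cong Y^{\ot\pi_0U}\ot\End_{\V_U}(M)
\cong\Sym\bigl(H^0(U)\ot Q\bigr)\ot\End_{\V_U}(M),
\end{equation}
natural for isomorphisms of modules and for restriction along
embeddings.
\end{prop}

\begin{pf}
All $\V_U$-modules are projective. Hence, by Lemma \ref{insert},
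\[
\Tor^{\T_U}(M^*,M)=M^*\ot_{\V_U}\Gamma_U\ot_{\V_U}M
=H^{\ot\pi_0U}\ot(M^*\ot_{\V_U}M).
\]
Dualizing gives the first isomorphism in (\ref{presheaf}), with the
stated naturality, as an isomorphism of $\End(M)$-bimodules.

We check that it respects products. Write
$M=\bigoplus_{\bf a}M_{\bf a}\ot(S_{a_1}\boxtimes\dots\boxtimes S_{a_n})$,
with one label for each disc. By Proposition \ref{disc} and the
K\"unneth formula,
\begin{equation}\label{blocks}
\Ext_{\T_U}(M,M)=\prod_{\bf a}\End(M_{\bf a})\ot Y_{a_1}\ot\dots\ot Y_{a_n}
\end{equation}
as algebras. So it suffices to treat the linear isomorphism
$\psi_a:Y_a\to Y$ obtained for one disc and $M=S_a$. Note that
$\psi_0=\id$.

Restrict $S_a$ to two disjoint subdiscs. The module $S_0\boxtimes S_a$
occurs once in the restriction. Projection to the corresponding factor
of (\ref{blocks}) gives an algebra homomorphism $Y_a\to Y\ot Y_a$. By
naturality it equals $(\id\ot\psi_a^{-1})\,\delta\,\psi_a$. For $a=0$
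this says that $\delta$ is multiplicative. For any $a$, its composite
with the augmentation of $Y_a$ is $\psi_a$. Thus $\psi_a$ is
multiplicative.

Now $Y$ is a connected, evenly graded Hopf algebra which is commutative
and cocommutative. It is therefore the symmetric algebra on its
primitive elements \cite{MM}. By its Poincar\'e series these have a
basis in degrees $2e_i$, and we identify them with $Q$. On primitive
elements $\delta$ is the diagonal map and the augmentation is zero.
These are the restriction maps for locally constant $Q$-valued
functions, which gives the second isomorphism in (\ref{presheaf}).
\end{pf}

\section{Acyclicity of the Truncated Theory}

Only the factor $\End_{\V_U}(V)$ in (\ref{presheaf}) depends on the
level. We now show that it does not contribute to the cohomology.

\subsection{Cohomology of the poset of discs}

For a presheaf $\A$ of vector spaces on $\De(X)$, let $H^p(\De(X),\A)$
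be the cohomology of the complex
$\prod_{U_0\subset\dots\subset U_p}\A(U_0)$. We call $\A$ \emph{locally
constant} if it inverts the inclusions that are bijective on
components. All presheaves below have this property.

\begin{lemma}\label{poset}
The constant presheaf $\C$ has cohomology $\C$. The presheaf
$U\mapsto H^0(U)$ has cohomology $H^*(X)$, naturally for
diffeomorphisms. If $\A$ and $\A'$ are locally constant presheaves of
finite-dimensional spaces, and each $H^p(\De(X),\A)$ is
finite-dimensional, then the cup product
\[
H^*(\De(X),\A)\ot H^*(\De(X),\A')\to H^*(\De(X),\A\ot\A')
\]
is an isomorphism.
\end{lemma}

\begin{pf}
The poset has a least element, which gives the first claim. The second
holds because the homotopy colimit of the spaces $U\in\De(X)$ is $X$
\cite[Theorem A.3.1]{HA}.

The localization of $\De(X)$ at the inclusions bijective on components
is the $\infty$-category of discs embedded in $X$
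\cite[Proposition 2.19]{AF}. The functor to it is cofinal, and it is
sifted \cite[Propositions 5.5.2.13 and 5.5.2.15]{HA}. So the diagonal
identifies the homotopy colimit of $\A^*\ot\A'^*$ with the tensor
product of the homotopy colimits of $\A^*$ and $\A'^*$. The last claim
is the dual statement.
\end{pf}

\subsection{The vanishing theorem}

\begin{prop}{\em (Acyclicity)}\label{acyclic}
Let $\A(U)=\End_{\V_U}(V)$. Then $H^0(\De(\Sigma),\A)=\C$, and
$H^p(\De(\Sigma),\A)=0$ for $p>0$.
\end{prop}

\begin{pf}
We first prove the same statement for $X=\Sigma\setminus Z$, where $Z$
is finite and nonempty.

Every ribbon graph is a composite of graphs that lie over members of
$\De(X)$. Hence $H^0(\De(X),\A)=\End_{\V_X}(V)$. By general position
the functor $\V_X\to\V_\Sigma$ is full and essentially surjective. So
$\End_{\V_X}(V)=\End_{\V_\Sigma}(V)=\C$.

As in Section 3.3, $H^p(\De(X),\A)$ is the space $\Hom(V,V[p])$ in
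$\int_X\Der(\V)$. Cut $X$ along properly embedded arcs into a disc
$X_1$ and a disjoint union $X_2$ of bands. The excision theorem
\cite[Lemma 3.18]{AF} gives
\[
\int_X\Der(\V)=\Der(\V_{X_1})\ot_{\Der(\mathcal C)}\Der(\V_{X_2}),
\]
where $\mathcal C$ is a fusion category, the product of one copy of
$\V$ for each arc. Let $\pi$ be the natural functor from
$\Der(\V_{X_1})\ot\Der(\V_{X_2})$ to this relative tensor product. Its
right adjoint $\pi^R$ is restriction to $X_1\sqcup X_2\in\De(X)$.

The functor $\pi$ arises from the bimodule functor
$\mu:\mathcal C\boxtimes\mathcal C\to\mathcal C$ by tensoring with the
two module categories. By rigidity the right adjoint $\mu^R$ is a
bimodule functor too, and it induces $\pi^R$. The counit
$\mu\mu^R\to\id$ is an epimorphism of bimodule endofunctors of
$\mathcal C$. These form the Drinfeld centre of $\mathcal C$, which is
semisimple \cite[Theorem 2.15]{ENO}. So the counit has a section.
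Consequently the identity functor is a retract of $\pi\pi^R$, and
$\pi^R$ is injective on $\Hom(V,V[p])$. After restriction to
$X_1\sqcup X_2$ this space vanishes for $p>0$, since $\V$ is
semisimple. This proves the statement for $X$.

For the closed surface, form the double complex whose $n$-th column is
the product, over all $(z_0,\dots,z_n)\in\Sigma^{n+1}$, of the cochain
complexes of $\A$ on $\De(\Sigma\setminus\{z_0,\dots,z_n\})$. A chain
$U_0\subset\dots\subset U_p$ occurs for exactly those tuples that lie
in $\Sigma\setminus U_p$. This set is nonempty, so its tuples form a
contractible simplicial set. The total cohomology is therefore
$H^*(\De(\Sigma),\A)$. On the other hand, by the first part of the
proof, it is the cohomology of the simplicial set of all tuples in
$\Sigma$ with constant coefficients $\C$. That is $\C$ in degree zero.
\end{pf}

\section{The Cohomology of a Closed Surface}

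\subsection{The spectral sequence}

Filter (\ref{double}) by $p$. This gives a multiplicative first
quadrant spectral sequence converging to $\HH^*(\Sigma)$, with
\[
E_2^{p,n}=H^p\bigl(\De(\Sigma),\,U\mapsto\Ext^n_{\T_U}(V,V)\bigr).
\]
By Proposition \ref{discs} the coefficients form the presheaf
$\Sym(H^0\ot Q)\ot\A$. Symmetric powers are direct summands of tensor
powers. So Lemma \ref{poset} and Proposition \ref{acyclic} give an
isomorphism of bigraded algebras
\begin{equation}\label{E2}
E_2=\Sym\bigl(H^*(\Sigma)\ot Q\bigr),
\end{equation}
where $H^p(\Sigma)\ot Q^n$ has bidegree $(p,n)$. Only even $n$ occur.

An orientation preserving diffeomorphism $f$ of $\Sigma$ gives an
automorphism of $\T_\Sigma$ that carries $\T_U$ to $\T_{fU}$. The
pullback of $V$ is a simple $\V_\Sigma$-module. It is thus isomorphic
to $V$, by an isomorphism unique up to a scalar. The scalar does not
affect cochains, so these diffeomorphisms act on (\ref{double}) by
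algebra automorphisms. Since (\ref{presheaf}) is natural, $f$ acts on
(\ref{E2}) through its action on $H^*(\Sigma)$.

\begin{lemma}\label{degen}
The spectral sequence degenerates at $E_2$. Hence (\ref{E2}) is the
associated graded algebra of $\HH^*(\Sigma)$.
\end{lemma}

\begin{pf}
Let $\iota$ be a hyperelliptic involution; for $g=0$ take the identity.
It acts on $H^p(\Sigma)$ by $(-1)^p$. So it acts on $E_2^{p,n}$ by
$(-1)^p=(-1)^{p+n}$. The differentials commute with $\iota$ and raise
$p+n$ by one. Therefore they vanish.
\end{pf}

\subsection{Reflections and the product}

It remains to rule out a noncommutative deformation of (\ref{E2}).

\begin{lemma}\label{reflect}
An orientation reversing diffeomorphism $f$ of $\Sigma$ induces a
graded anti-automorphism $\sigma$ of $\HH^*(\Sigma)$ which preserves
the filtration. It acts on $E_2^{p,n}$ by
$(-1)^{n/2}\Sym(f^*\ot\id_Q)$.
\end{lemma}

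\begin{pf}
The map $(z,t)\mapsto(f(z),1-t)$ preserves the orientation of
$\Sigma\times[0,1]$. It therefore preserves the skein relations. Apply
it to ribbon graphs, and apply $\omega$ to all colours. We obtain a
contravariant automorphism $\hat f$ of $\T_\Sigma$, which carries
$\T_U$ to $\T_{fU}$ and descends to $\V_\Sigma$. The
$\V_\Sigma$-module $(V\circ\hat f)^*$ is simple, so it is isomorphic to
$V$. By (\ref{rev}) we get anti-isomorphisms
$C^*(\T_{fU},V)\to C^*(\T_U,V)$, compatible with restriction. They
define an automorphism of the double complex (\ref{double}). The
simplicial cup product is commutative up to a natural homotopy. Hence
the induced map $\sigma$ on cohomology reverses products.

Choose oriented coordinates on the components of $U$ and $fU$ in which
$f$ is $(x,y)\mapsto(-x,y)$. On each component $\hat f$ rotates graphs
by the angle $\pi$ in the plane of their diagrams and applies $\omega$.
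This rotation is the duality functor of $\T$, so $\hat f$ is isomorphic
to $d$ on each component. In the decomposition (\ref{blocks}) it thus
preserves the labels $\bf a$. It acts by a transposition on
$\End(M_{\bf a})$, and by the signs of Proposition \ref{disc} on the
factors $Y_{a_i}$. On the part of degree $n$ of the subpresheaf
$\Sym(H^0\ot Q)\ot1$ it is therefore $(-1)^{n/2}$ times the pullback by
$f$. By Section 8.1 this subpresheaf carries all of $E_2$.
\end{pf}

\begin{pf}[Proof of Theorem \ref{main}]
Fix $N$ and work in the finite-dimensional algebra
$\HH^*(\Sigma)/\HH^{>N}(\Sigma)$. Let $\mathbf G$ be the Zariski closure
of the group of operators given by orientation preserving
diffeomorphisms. Its elements preserve the grading, the product and the
filtration. Its image on the associated graded algebra is a closed
subgroup containing the image of $\Sp(2g,\Z)$. It therefore contains
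the image of $\Sp(2g,\C)$.

Take $f$ and $\sigma$ as in Lemma \ref{reflect}. On $H^1(\Sigma)$ both
$f^*$ and the scalar $i=\sqrt{-1}$ change the sign of the intersection
form. So $i\,(f^*)^{-1}$ is symplectic, and it is induced by some
$\gamma\in\mathbf G$. Since $f^*=-1$ on $H^2(\Sigma)$, the
anti-automorphism $\gamma\sigma$ acts on $E_2^{p,n}$ by
\[
i^p(-1)^{n/2}=i^{p+n}.
\]
Compose it with the automorphism that multiplies by $i^{-j}$ in total
degree $j$. The result is a unipotent graded anti-automorphism $u$.

Now $u^2$ is a unipotent automorphism, so $\log u^2$ is a derivation.
Hence $u=\exp(\frac12\log u^2)$ is an automorphism as well. It follows
that the product is graded commutative. As $N$ was arbitrary,
$\HH^*(\Sigma)$ is graded commutative.

Lift the generating space $H^*(\Sigma)\ot Q$ of (\ref{E2}) to
$\HH^*(\Sigma)$, respecting degree and filtration. By commutativity the
lift extends to a filtered algebra homomorphism
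\begin{equation}\label{iso}
\Sym\bigl(H^*(\Sigma)\ot Q\bigr)\to\HH^*(\Sigma).
\end{equation}
By Lemma \ref{degen} it is bijective on associated graded algebras. The
filtration is finite in each degree, so (\ref{iso}) is bijective.
Comparison with (\ref{AB}) completes the proof.
\end{pf}

\subsection{Varying the level}

Replace $q$ by $qe^\epsilon\in\C[[\epsilon]]$. Tilting modules lift to
this ring, and the spaces of morphisms between the lifts are free and
reduce to those of $\T$; cf.\ \cite[II.E]{Ja}. We get a flat
deformation of the diagram of categories $\T_U$, $U\in\De(\Sigma)$.
Trivialize the morphism spaces linearly modulo $\epsilon^2$. The first
order corrections to composition and to the inclusion functors,
evaluated in $V$, form a cocycle in $C^{0,2}\oplus C^{1,1}$. Its class
$o\in\HH^2(\Sigma)$ is the obstruction referred to in Proposition
\ref{level}.

\medskip
\begin{pf}[Proof of Proposition \ref{level}]
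By Theorem \ref{main} it suffices to show that $o\ne0$. If $o=0$, then
the restriction of $V$ to a disc lifts to a module $\widetilde V$ over
the deformed category, with values in free
$\C[\epsilon]/\epsilon^2$-modules.

Choose a dominant weight $\mu$ with $(\mu,\theta)=k+1$. By linkage,
$T=T(\mu)$ is a Weyl module. We have $(\mu+\rho,\theta)=\kappa$, while
$0<(\mu+\rho,\alpha)<\kappa$ for all other positive roots $\alpha$. So
exactly one factor of Weyl's dimension formula vanishes at $q$, and the
deformed quantum dimension of $T$ is $c\epsilon+O(\epsilon^2)$ with
$c\ne0$.

For any object $x$ the morphism $c\epsilon\,\id_x$ thus factors through
$x\ot T\ot T^*$. The module $V$ vanishes on this object, since $FT=0$.
So does $\widetilde V$. Hence $\epsilon$ annihilates the free module
$\widetilde V(x)$ for every $x$. This is impossible, because $V\ne0$.
\end{pf}

\section{The Action of the Mapping Class Group}

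We have let diffeomorphisms act on $\HH^*(\Sigma)$. It remains to show
that isotopies act trivially and to choose (\ref{iso}) equivariantly.

\medskip
\begin{pf}[Proof of Theorem \ref{equiv}]
Diffeomorphisms isotopic to the identity act trivially on (\ref{E2}).
Their image in $GL(\HH^j(\Sigma))$ is therefore a unipotent group, and
in particular nilpotent. They form a perfect group \cite{Th}, so the
image is trivial. Thus the mapping class group acts. The assertion on
the associated graded algebra follows from Lemma \ref{degen} and
(\ref{AB}).

Let $g\ge3$. The involution $\iota$ acts by $(-1)^j$ on the associated
graded space of $\HH^j(\Sigma)$, hence on $\HH^j(\Sigma)$ itself. The
image $I$ of the Torelli group in $GL(\HH^j(\Sigma))$ is unipotent, and
it commutes with this scalar. By Johnson's theorems \cite{Jo} the
Torelli group is finitely generated, and its first rational homology is
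$\Lambda^3H_1/H_1$, where $H_1=H_1(\Sigma,\mathbb Q)$. Conjugation with
$\iota$ acts on this space by $-1$. It follows that $I$ is a finitely
generated nilpotent group with finite abelianization. So $I$ is finite.
A finite unipotent group over $\C$ is trivial.

The action therefore factors through $\Sp(2g,\Z)$. Finite-dimensional
complex representations of this group are completely reducible
\cite[\S16]{BMS}. Hence the lift of $H^*(\Sigma)\ot Q$ used in
(\ref{iso}) can be chosen equivariantly.
\end{pf}

\section{Comments}

\subsection{The role of truncation}

If $\T$ is replaced by $\V$ in (\ref{double}), the cohomology becomes
$\C$, by Proposition \ref{acyclic}. All classes of positive degree thus
come from tilting modules of quantum dimension zero. Section 5 shows
how this happens. Each dominant alcove contributes one class on a disc,
in twice the number of walls that separate it from the fundamental
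alcove. These are the dimensions of the cells in Bott's decomposition
of $\Omega K$. Changing the level changes the size of the alcoves but
not their arrangement, and this is why the answer is independent
of $k$.

\subsection{Open problems}

Theorem \ref{main} concerns the derived category of all observables,
and its classical counterpart is the moduli stack. One can also form
the Yoneda algebra of the single space $V(\emptyset)$ over the single
algebra $\End_{\T_\Sigma}(\emptyset)$. We have not computed it. It is
natural to ask whether this passage removes the unstable bundles, and
whether it leads to the intersection numbers of \cite{Wi,JK}.

The isomorphism (\ref{iso}) depends on choices, and it is a statement
about cohomology. If the differential graded algebra (\ref{double})
were shown to be formal, the subcategory generated by $V$ would be
equivalent to the one generated by the constant sheaf on the moduli
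stack. We also do not know whether (\ref{iso}) can be made equivariant
in genus one and two.

\begin{thebibliography}{99}
\bibitem{AGS} A. Yu. Alekseev, H. Grosse, V. Schomerus,
{\em Combinatorial quantization of the Hamiltonian Chern-Simons theory
I, II}, Commun. Math. Phys. {\bf 172} (1995) 317; {\bf 174} (1996) 561
\bibitem{AS} A. Yu. Alekseev, V. Schomerus, {\em Representation theory
of Chern-Simons observables}, Duke Math. J. {\bf 85} (1996) 447
\bibitem{An} H. H. Andersen, {\em The strong linkage principle for
quantum groups at roots of 1}, J. Algebra {\bf 260} (2003) 2
\bibitem{AP} H. H. Andersen, J. Paradowski, {\em Fusion categories
arising from semisimple Lie algebras}, Commun. Math. Phys. {\bf 169}
(1995) 563
\bibitem{AST} H. H. Andersen, C. Stroppel, D. Tubbenhauer,
{\em Cellular structures using $U_q$-tilting modules}, Pacific J. Math.
{\bf 292} (2018) 21
\bibitem{AB} M. Atiyah, R. Bott, {\em The Yang-Mills equations over
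Riemann surfaces}, Phil. Trans. Roy. Soc. London A {\bf 308} (1983) 523
\bibitem{AF} D. Ayala, J. Francis, {\em Factorization homology of
topological manifolds}, J. Topol. {\bf 8} (2015) 1045
\bibitem{Bai} C.-Y. Bai, {\em Derived skein module}, arXiv:2606.11122
\bibitem{BK} B. Bakalov, A. Kirillov Jr., {\em Lectures on tensor
categories and modular functors}, AMS 2001
\bibitem{BMS} H. Bass, J. Milnor, J.-P. Serre, {\em Solution of the
congruence subgroup problem for $SL_n$ $(n\ge3)$ and $Sp_{2n}$
$(n\ge2)$}, Publ. Math. IH\'ES {\bf 33} (1967) 59
\bibitem{BBJ} D. Ben-Zvi, A. Brochier, D. Jordan, {\em Integrating
quantum groups over surfaces}, J. Topol. {\bf 11} (2018) 874;
{\em Quantum character varieties and braided module categories},
Selecta Math. {\bf 24} (2018) 4711
\bibitem{BN} D. Ben-Zvi, D. Nadler, {\em Betti geometric Langlands},
Proc. Sympos. Pure Math. {\bf 97.2} (2018) 3
\bibitem{Bo} R. Bott, {\em An application of the Morse theory to the
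topology of Lie groups}, Bull. Soc. Math. France {\bf 84} (1956) 251
\bibitem{Co} J. Cooke, {\em Excision of skein categories and
factorisation homology}, Adv. Math. {\bf 414} (2023), arXiv:1910.02630
\bibitem{ENO} P. Etingof, D. Nikshych, V. Ostrik, {\em On fusion
categories}, Ann. of Math. {\bf 162} (2005) 581
\bibitem{GL} D. Gaitsgory, J. Lurie, {\em Weil's conjecture for
function fields, Volume I}, Princeton University Press 2019
\bibitem{GaLe} H. Garland, J. Lepowsky, {\em Lie algebra homology and
the Macdonald-Kac formulas}, Invent. Math. {\bf 34} (1976) 37
\bibitem{Gr} J. Gruber, {\em Linkage and translation for tensor
products of representations of simple algebraic groups and quantum
groups}, arXiv:2304.07796
\bibitem{GW} S. Gukov, E. Witten, {\em Branes and quantization},
Adv. Theor. Math. Phys. {\bf 13} (2009) 1445
\bibitem{Ja} J. C. Jantzen, {\em Representations of algebraic groups},
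second edition, AMS 2003
\bibitem{JK} L. Jeffrey, F. Kirwan, {\em Intersection theory on moduli
spaces of holomorphic bundles of arbitrary rank on a Riemann surface},
Ann. of Math. {\bf 148} (1998) 109
\bibitem{Jo} D. Johnson, {\em The structure of the Torelli group
I, III}, Ann. of Math. {\bf 118} (1983) 423; Topology {\bf 24} (1985)
127
\bibitem{KT} A. Kirillov Jr., Y. H. Tham, {\em Factorization homology
and 4D TQFT}, Quantum Topol. {\bf 13} (2022), arXiv:2002.08571
\bibitem{Ku} S. Kumar, {\em Kac-Moody groups, their flag varieties and
representation theory}, Birkh\"auser 2002
\bibitem{LMSS} S. Lentner, S. N. Mierach, C. Schweigert,
Y. Sommerh\"auser, {\em Hochschild cohomology, modular tensor
categories, and mapping class groups I}, Springer 2023; {\em II},
arXiv:2608.11193
\bibitem{HA} J. Lurie, {\em Higher algebra}, version of September 2017
\bibitem{Lu} G. Lusztig, {\em Introduction to quantum groups},
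Birkh\"auser 1993
\bibitem{MM} J. Milnor, J. Moore, {\em On the structure of Hopf
algebras}, Ann. of Math. {\bf 81} (1965) 211
\bibitem{MW} S. Morrison, K. Walker, {\em Blob homology}, Geom. Topol.
{\bf 16} (2012) 1481
\bibitem{Ra} J. R{\aa}de, {\em On the Yang-Mills heat equation in two
and three dimensions}, J. reine angew. Math. {\bf 431} (1992) 123
\bibitem{Sa} S. Sawin, {\em Quantum groups at roots of unity and
modularity}, J. Knot Theory Ramifications {\bf 15} (2006) 1245
\bibitem{Th} W. Thurston, {\em Foliations and groups of
diffeomorphisms}, Bull. Amer. Math. Soc. {\bf 80} (1974) 304
\bibitem{Wi} E. Witten, {\em Two dimensional gauge theories revisited},
J. Geom. Phys. {\bf 9} (1992) 303
\end{thebibliography}
\end{document}
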